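\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\tC}{\widetilde C_*}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Res}{Res}
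\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The optimal $h$-principle for strata]{The optimal range of the $h$-principle for strata of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact range in which a stratum of abelian differentials is approximated in homology by Tosteson's space of continuous jets. For a stratum with $m$ simple zeros, in any genus $g$, the first nonzero relative homology group lies in degree $\lfloor m/2\rfloor+1$. It follows that the rational cohomology of the stratum vanishes in positive degrees below $\min(\lfloor m/2\rfloor,\lfloor 2g/3\rfloor)$. The ranges of Tosteson and of Chen--Larson contain no positive degree unless $m>g$. The proof uses a duality to pass from differentials with prescribed zeros to functions with prescribed poles, which we study by cutting along arcs.
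\end{abstract}

\maketitle

\section{Introduction}

Let $g\geq 2$ and let $\mu$ be a partition of $2g-2$. The \textbf{stratum} $\cH_{g,\mu}$ is the moduli stack of pairs $(C,\omega)$, where $C$ is a smooth curve of genus $g$ and $\omega$ is a holomorphic one-form whose (unlabeled) zeros have multiplicities $\mu$. We write $m_1(\mu)$ for the number of simple zeros.

Kontsevich--Zorich \cite{KZ} determined $H_0$ of every stratum. In higher degrees, Tosteson \cite{Tos} and Chen--Larson \cite{CL} recently proved analogues of the theorems of Harer and Madsen--Weiss, for strata in which the simple zeros outnumber the genus. We remove this restriction, and determine the exact range of the $h$-principle behind Tosteson's results.

\subsection*{Rational cohomology}

\begin{thm}\label{rational}
We have $H^i(\cH_{g,\mu},\bbQ)=0$ for
\[0<i<\min\bigl(\lfloor m_1(\mu)/2\rfloor,\ \lfloor 2g/3\rfloor\bigr).\]
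\end{thm}

We call the degrees below this minimum the \textbf{stable range}.

\begin{remark}
Tosteson's main theorem is this vanishing for $i\leq m_1(\mu)/2-2g/3$, and Chen--Larson obtain it for $i\leq m_1(\mu)/2-g/2$. Neither says anything when $m_1(\mu)\leq g+1$. Theorem \ref{rational} applies, for instance, to $\mu=(2g-2-m,1^m)$ with $m$ fixed and $g$ arbitrarily large. For the principal stratum it raises the slope in $g$ from $1/2$ to the slope $2/3$ of Harer stability.
\end{remark}

\begin{cor}\label{picard}
In the stable range, $H^*(\mathbb P\cH_{g,\mu},\bbQ)$ is the polynomial ring on $\eta=c_1(\mathcal O(1))$. If $m_1(\mu)\geq 6$ and $g\geq 5$, then $\Pic(\cH_{g,\mu})$ is finite.
\end{cor}

The corresponding hypothesis for the Picard group in \cite{Tos} is $m_1(\mu)\geq 4g/3+6$.

\subsection*{The optimal $h$-principle}
We recall the topological model of \cite{Tos}. A point of $\cH_{g,\mu}^{\tp}$ consists of a curve $C$, a divisor $D$ whose multiplicities are the parts of $\mu$ greater than $1$, and a nowhere zero continuous section $s$ of the jet bundle $J^1(\Omega^1_C(-D))$. The image $s_0$ of $s$ in $\Omega^1_C(-D)$ is required to be nonzero at the points of $D$. Taking first jets gives a map $\cH_{g,\mu}\to\cH_{g,\mu}^{\tp}$.

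\begin{thm}\label{hprinciple}
For every $g\geq2$ and every $\mu$, the relative homology group $H_i(\cH_{g,\mu}^{\tp},\cH_{g,\mu};\bbZ)$ is zero for $i\leq\lfloor m_1(\mu)/2\rfloor$ and nonzero for $i=\lfloor m_1(\mu)/2\rfloor+1$.
\end{thm}

So $H_i(\cH_{g,\mu},\bbZ)\to H_i(\cH_{g,\mu}^{\tp},\bbZ)$ is bijective for $i<\lfloor m_1(\mu)/2\rfloor$ and surjective for $i=\lfloor m_1(\mu)/2\rfloor$. We will see that with $\bbF_2$ coefficients it fails to be surjective in every larger degree.

\subsection*{Stabilization maps}
Let $\cH^1_{g,\mu}$ be the stratum with an extra framed point at which $\omega\neq0$. Gluing in a slit torus at this point adds two simple zeros and defines the stabilization map of \cite{Tos}.

\begin{cor}\label{stabilization}
The map $H_i(\cH^1_{g,\mu},\bbZ)\to H_i(\cH^1_{g+1,\mu+1+1},\bbZ)$ is an isomorphism in the stable range.
\end{cor}

\subsection{Proof method and structure of paper}
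Let $\cT_{g,k}$ be the Teichm\"uller space of curves with $k$ marked points $p_1,\dots,p_k$. For $\ba=(a_1,\dots,a_k)\in\bbN^k$, put $D=\sum a_ip_i$ and $N=\sum a_i$, and define
\begin{align*}
Y_\ba&=\{C\in\cT_{g,k},\ \omega\in H^0(\Omega^1_C(-D))\text{ nonzero}\},\\
X_\ba&=\{C\in\cT_{g,k},\ f\in H^0(\mathcal O_C(D))\text{ nonconstant}\}.
\end{align*}
Vassiliev's method expresses the homology of a stratum in terms of the spaces $Y_\ba$. In \cite{Tos} and \cite{CL} these are treated as vector bundles minus their zero sections, away from a locus of large codimension. This is only possible for $N<g$, since otherwise $Y_\ba$ does not dominate $\cT_{g,k}$. The following theorem holds for all $N$.

\begin{thm}\label{forms}
We have $\widetilde H_i(Y_\ba,\bbZ)=0$ for $i<2g-2-N$.
\end{thm}

The residue pairing identifies the reduced homology of $Y_\ba$ with that of $X_\ba$, up to a shift by $2N-2g$. We bound the homology of $X_\ba$ by cutting curves along horizontal trajectories of $f$. This lowers the first Betti number and preserves the degree, so that eventually Riemann--Roch applies.

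In \S\ref{sec:arcs} we study the complex of arcs that records the cuts. Theorem \ref{forms} is proved in \S\ref{sec:bounds} and Theorem \ref{hprinciple} in \S\ref{sec:h}. The remaining statements are deduced in \S\ref{sec:stable}.

\subsection{Relation to other work}
The space $\cH^{\tp}_{g,\mu}$ and the computation of its stable homology are due to Tosteson, and we quote the latter in \S\ref{sec:stable}. The argument of \S\ref{sec:resolve} is a version of his, which follows Vassiliev \cite{Vas} and Aumonier \cite{Aum}. The projectivizations of the $Y_\ba$, taken over moduli space, are the partial compactifications used by Chen--Larson. Both papers, and Salter's work on fundamental groups of strata \cite{Sal}, use the dimensions of Hurwitz spaces. We use their homology.

Bianchi \cite{Bia} proved that the Hurwitz spaces of \S\ref{sec:edges} are contractible when $N\geq 2g+k-1$. In that case $Y_\ba$ is empty, so we need to treat smaller degrees. The slit description we use is that of B\"odigheimer and Bianchi \cite{Bod,Bia}. Induction by cutting along arcs goes back to Harer \cite{Har}, and for Hurwitz spaces to Ellenberg--Venkatesh--Westerland \cite{EVW}. For $N=2$ our acyclic systems are the disordered arcs of Harr--Vistrup--Wahl \cite{HVW}. Proposition \ref{duality} is a topological form of the projectivization formula for a map of vector bundles and its transpose; see \cite{Jia}.

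\subsection{Further questions}
Theorem \ref{hprinciple} is sharp, but we do not prove that Theorem \ref{rational} is. The class that obstructs the $h$-principle is a mod $2$ class. Can $\lfloor m_1(\mu)/2\rfloor$ be replaced by $m_1(\mu)$ in Theorem \ref{rational}?

The term $2g/3$ appears to be necessary. Chen--Larson conjecture that $\eta^{\lfloor g/3\rfloor+1}=0$, and verify this for $g\leq30$. By the Gysin sequence, this relation forces $H^i(\cH_{g,\mu},\bbQ)\neq0$ for some $0<i\leq2\lfloor g/3\rfloor+1$.

\subsection{Notation}
\begin{itemize}
\item Homology is integral unless stated otherwise, and $0\in\bbN$.
\item For a chain complex $A$, we write $A\geq d$ if $H_i(A)=0$ for $i<d$. The shift $A[r]$ raises degrees by $r$.
\item $\tC(Z)$ is the augmented singular chain complex. Thus $\tC(\emptyset)$ is $\bbZ$ in degree $-1$.
\item Let $\cA$ be a family of finite sets closed under taking subsets, and let $A_\tau$, $\tau\in\cA$, be complexes with compatible maps $A_\tau\to A_{\tau'}$ for $\tau'\subset\tau$. Then $\Tot_\tau A_\tau=\bigoplus_\tau A_\tau[|\tau|]$ is the total complex, including the term $\tau=\emptyset$. For a cubical diagram this is the total cofiber.
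\item We put $\bbZ\langle\cA\rangle=\Tot_{\tau\in\cA}\bbZ$. If $\cA$ consists of the independent sets of a matroid of rank $r$, this complex has homology only in degree $r$ \cite{Bjo}.
\end{itemize}

\section{Complexes of acyclic arc systems}\label{sec:arcs}

\subsection{Definitions}
Let $\Sigma$ be a compact connected oriented surface of genus $g\geq1$ with $k\geq1$ boundary circles, and let $b=2g+k-1$ be its first Betti number. Let $\Delta\subset\partial\Sigma$ be a set of $N$ points, with $a_i\geq1$ of them on the $i$th circle.

An \textbf{arc system} is a set of distinct isotopy classes of arcs with endpoints in $\Delta$ that can be drawn with disjoint interiors. It is \textbf{nonseparating} if its complement is connected, or equivalently if its classes are independent in $H_1(\Sigma,\partial\Sigma;\bbF_2)\cong\bbF_2^{\,b}$. At each point of $\Delta$, we order the ends of the arcs against the orientation of $\partial\Sigma$.

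\begin{defn}
A \textbf{height function} on a system $\tau$ is a function $\tau\to\bbR$ that is strictly increasing along the ends at each point of $\Delta$. We call $\tau$ \textbf{acyclic} if it has one. A \textbf{trivial arc} is an arc parallel to a boundary segment between two distinct consecutive points of $\Delta$. We let $\cA$ be the family of acyclic systems $\sigma\sqcup S$, where $\sigma$ is nonseparating and $S$ consists of trivial arcs.
\end{defn}

We regard a system as a graph on the vertex set $\Delta$. A \textbf{bridge} of a graph is an edge lying on no cycle. If $e$ is a bridge of $\tau\cup e$, then
\begin{equation}\label{bridge}
\tau\cup e\text{ is acyclic}\iff\tau\text{ is acyclic},
\end{equation}
because the heights on the two sides of $e$ can be translated independently.

\subsection{A connectivity bound}

\begin{prop}\label{nerve}
We have $\bbZ\langle\cA\rangle\geq N-1$.
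\end{prop}

The proof combines two lemmas. The first accounts for points on the same boundary circle, and the second for different circles.

\begin{lem}\label{deletion}
Let $\tau\sqcup T$ be an arc system with $\tau$ acyclic. Suppose that the graph $\tau$ has $r$ more components than the graph $\tau\cup T$. Then
\[\bbZ\langle\{S\subset T\mid\tau\cup S\text{ is acyclic}\}\rangle\geq r.\]
\end{lem}
\begin{proof}
We induct on $|T|$. If $r>0$, choose $e\in T$ joining two components of $\tau$, so that $\tau\cup e$ is acyclic. If $e$ is a bridge of $\tau\cup T$, the family is a cone by \eqref{bridge}. Otherwise, the sets not containing $e$ span the complex for $(\tau,T-e)$, which is $\geq r$. The quotient is the complex for $(\tau\cup e,T-e)$ shifted by one, which is $\geq(r-1)+1$.
\end{proof}

\begin{lem}\label{forests}
Let $\Sigma'$ be a compact connected oriented surface with marked points on its boundary, at least one on each circle. Partition the circles into $c\geq1$ classes. Let $\cB$ be the family of arc systems that form a forest when each class is regarded as one vertex. Then $\bbZ\langle\cB\rangle\geq c-1$.
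\end{lem}
\begin{proof}
Let $\cF(\Sigma')$ be the poset of systems of essential arcs that cut $\Sigma'$ into discs. We recall why it is contractible, by induction on the number of arcs in a triangulation. For a disc, the empty system is a least element. For any other $\Sigma'$, the poset of nonempty systems of essential arcs is contractible by Hatcher's theorem \cite{Hat}. For such a system $\tau$, the poset $\cF_{\supset\tau}$ is the product of the posets $\cF$ of the complementary pieces, so it is contractible. Quillen's Theorem A then shows that $\cF(\Sigma')$ is contractible.

It follows that $\bbZ\langle\cB\rangle\simeq\Tot_{\beta\in\cB}C_*(\cF_{\supset\beta})$. Filter the right side by the dimension of simplices of $\cF(\Sigma')$. A simplex $\tau_0\subset\dots\subset\tau_p$ contributes the complex of forests contained in $\tau_0$, shifted by $p$. Since $\tau_0$ cuts $\Sigma'$ into discs, it connects all $c$ classes. So its forests form a matroid of rank $c-1$.
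\end{proof}

\begin{proof}[Proof of Proposition \ref{nerve}]
Regard $\sigma$ as a graph whose vertices are the boundary circles, and write $\sigma=\sigma_0\sqcup\beta$, where $\beta$ is the set of bridges of this graph. Deleting an element of $\beta\cup S$ preserves $\sigma_0$, and deleting an element of $\sigma_0$ makes it smaller. So we can filter $\bbZ\langle\cA\rangle$ by $|\sigma_0|$, and the associated graded complex is a sum over $\sigma_0$.

Fix $\sigma_0$, and let $\Sigma'$ be $\Sigma$ cut along $\sigma_0$, marked by the preimage of $\Delta$. The $c$ components of $\partial\Sigma\cup\sigma_0$ partition its boundary circles. Cutting along a forest $\beta\in\cB$ keeps the surface connected, because each successive cut joins two different circles. By \eqref{bridge}, $\sigma_0\cup\beta\cup S$ is acyclic exactly when $\sigma_0\cup S$ is. Hence the summand of $\sigma_0$ is the tensor product of $\bbZ\langle\cB\rangle[|\sigma_0|]$ with the complex of Lemma \ref{deletion}, for $\tau=\sigma_0$ and $T$ the set of all trivial arcs.

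On the vertex set $\Delta$, the graph $\sigma_0$ has at least $N-|\sigma_0|$ components, and $\sigma_0\cup T$ has $c$. So the summand is
\[\geq|\sigma_0|+(c-1)+(N-|\sigma_0|-c)=N-1.\qedhere\]
\end{proof}

\section{Connectivity bounds}\label{sec:bounds}

In this section we prove Theorem \ref{forms}. We use the spaces $X_\ba$ and $Y_\ba$ whenever $g\geq1$ and $2g-2+k>0$.

\subsection{Duality}
Over $\cT=\cT_{g,k}$, let $E$ be the Hodge bundle, and let $V$ be the rank $N$ bundle of principal parts $H^0(\mathcal O(D)/\mathcal O)$. Write $E^\circ,V^\circ$ for the complements of the zero sections, and put
\[B(v,\omega)=\sum_i\Res_{p_i}(v\omega).\]
Then $Y_\ba\subset E^\circ$ is defined by the $N$ equations $B(-,\omega)=0$. By Serre duality, the quotient $X_\ba/\bbC$ by additive constants is the subset of $V^\circ$ defined by the $g$ equations $B(v,-)=0$. The next lemma is a standard variational computation; compare \cite{ELSV}.

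\begin{lem}\label{transverse}
Both systems of equations are transverse.
\end{lem}
\begin{proof}
A failure of either gives a critical point $(C,v,\omega)$ of $B$ on $V^\circ\times_\cT E^\circ$. The vanishing of the derivatives along the fibers says that $v$ is the principal part of a nonconstant function $f$, and that $\omega$ vanishes on $D$.

Deform $C$ by a Beltrami differential $t\nu$ supported in a coordinate disc away from the $p_i$. Extend $\omega$ to holomorphic forms $\omega_t$, written $h_t(dz+t\nu\,d\bar z)$ on the disc. By Stokes' theorem,
\[2\pi i\,B(v,\omega_t)=\pm\int df\wedge\omega_t=\pm\, t\int f'h_t\,\nu\,dz\wedge d\bar z.\]
For suitable $\nu$ the derivative at $t=0$ is nonzero, a contradiction.
\end{proof}

Thus $X_\ba$ is a complex manifold of dimension $2g-2+k+N$. Applying the lemma to smaller divisors, we see that the loci where the pole order at $p_i$ drops form a simple normal crossing divisor in $X_\ba$, cut out by the leading coefficients.

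\begin{prop}\label{duality}
We have $\widetilde H_i(Y_\ba)\cong\widetilde H_{i+2N-2g}(X_\ba)$ for all $i$.
\end{prop}
\begin{proof}
Let $O=\{B=1\}\subset V\times_\cT E$. We compute in two ways the total cofiber of the square
\[\begin{array}{ccc}O&\longrightarrow&V^\circ\\ \downarrow&&\downarrow\\ E^\circ&\longrightarrow&\cT.\end{array}\]
The space $O$ is an affine bundle over $V^\circ-X_\ba/\bbC$. By the Thom isomorphism, the cofiber of the top row has homology $H_{*-2g}(X_\ba)$. The cofiber of the bottom row has homology $\bbZ$ in degree $2g$.

The map $v\mapsto B(v,-)$ identifies a small normal sphere of $X_\ba/\bbC$ with a sphere around the origin in a fiber of $E^*$. Lift this sphere to $O$ using a Hermitian metric. It then maps to $E^\circ\simeq S^{2g-1}$ with degree $\pm1$. So the induced map $H_0(X_\ba)\to\bbZ$ sends each point to $\pm1$, and the total cofiber has homology $\widetilde H_{*-2g-1}(X_\ba)$. The same argument for the columns gives $\widetilde H_{*-2N-1}(Y_\ba)$.
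\end{proof}

\subsection{Resolving Hurwitz spaces}\label{sec:edges}
Let $\cT(\Sigma)$ be the Teichm\"uller space of curves with a tangent direction at each $p_i$. Here a marking is an identification of $\Sigma$ with the real oriented blow-up of $C$ at the $p_i$, taken up to isotopy fixing the boundary, and each boundary circle is parametrized by the angle from the chosen direction. For $g\geq1$ we have $\cT(\Sigma)\cong\cT_{g,k}\times\bbR^k$, where $\bbR^k$ acts by rotating the directions.

If $f$ has a pole of order at most $a_i$ at $p_i$, let $c_i\in\bbC$ be its coefficient of $z^{-a_i}$. Here $z$ is a local coordinate with $dz=1$ on the unit vector in the chosen direction, for some smooth family of metrics. When all $a_i\geq1$, we define the \textbf{Hurwitz space}
\[\Hur(\Sigma,\ba)=\{C\in\cT(\Sigma),\ f\in H^0(\mathcal O(D))\mid c_i>0\text{ for all }i\}.\]
We also allow $g=0$, where we take marked pairs $(C,f)$ up to isomorphism.

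Suppose that $N\geq b$. Then $\deg(D-\sum p_i)\geq2g-1$, so by Riemann--Roch the functions with given leading coefficients form an affine bundle, and $\Hur(\Sigma,\ba)$ is contractible. This is \cite[Theorem 4.1]{Bia}, and it covers every case with $g=0$. We will prove the following.

\begin{thm}\label{functions}
We have $\tC(\Hur(\Sigma,\ba))\geq N-2$ and $\tC(X_\ba)\geq N-2$.
\end{thm}

Together with Proposition \ref{duality}, this gives Theorem \ref{forms}.

For the rest of this subsection, let $g\geq1$ and $M=\Hur(\Sigma,\ba)$. Let $\Delta\subset\partial\Sigma$ be the set of $N$ directions along which $f\to-\infty$; it does not depend on $f\in M$. Away from its poles, $f$ has $\dim_\bbC M$ critical points, counted with multiplicity.

From a simple critical point with critical value $w$ there emanate two lifts of the ray $w+\bbR_{\leq0}$. If neither meets another critical point, their union is an arc with endpoints in $\Delta$, which we call an \textbf{edge} of $f$. The edges are disjoint, and $\Im f$ is a height function on them. In particular no two are parallel, and they form an acyclic system. For a system $\tau$, let
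\[U_\tau=\{f\in M\mid\text{every arc of $\tau$ is an edge of $f$}\}.\]
This is an open set. It is the intersection of the $U_e$ for $e\in\tau$, and is empty unless $\tau$ is acyclic.

For $\tau$ acyclic, let $\Sigma_\tau$ be obtained by cutting along $\tau$ and collapsing each side of each cut to a point. Acyclicity ensures that no boundary circle is collapsed entirely. The map $\arg f:\partial\Sigma\to S^1$ descends to a covering $\partial\Sigma_\tau\to S^1$ of degree $N$, which specifies pole orders for $\Sigma_\tau$. Let $\Hur(\Sigma_\tau)$ be the product of the Hurwitz spaces of its components.

\begin{lem}\label{cut}
If $\tau$ is acyclic, then $U_\tau\simeq\Hur(\Sigma_\tau)$.
\end{lem}
\begin{proof}
Given $f\in U_\tau$, cut along each $e\in\tau$, and close up each side of the cut by identifying points with the same value of $f$. We obtain $f'\in\Hur(\Sigma_\tau)$. The two sides of $e$ become two slits, which start at specified directions at infinity and lift the ray $w_e+\bbR_{\leq0}$, where $w_e$ is the critical value on $e$. They contain no critical point of $f'$.

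Conversely, take $f'$ and numbers $w_e$ such that $(\Im w_e)$ is a height function and these lifts avoid the critical points of $f'$. The height condition says that the slits at each direction at infinity are distinct and in the correct order. Regluing them crosswise recovers a point of $U_\tau$. Markings correspond, because the stabilizer of $\tau$ in the mapping class group of $\Sigma$ is the mapping class group of the cut surface.

So $(f',(w_e))$ are coordinates on $U_\tau$. The height functions form a nonempty convex set. For fixed $f'$ and fixed heights, each $\Re w_e$ ranges over an interval $(-\infty,t_e)$ with $t_e>-\infty$, and these conditions are open. The lemma follows.
\end{proof}

\begin{lem}\label{cover}
For every open $O\subset M$, we have $\Tot_\sigma C_*(O\cap U_\sigma)\geq b$, where $\sigma$ ranges over the nonseparating systems.
\end{lem}
\begin{proof}
Let $\rho(f)$ be the rank of the span of the edges of $f$ in $H_1(\Sigma,\partial\Sigma;\bbF_2)$. We first show that the closed set $\{\rho\leq q\}$ has real codimension at least $b-q$.

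For generic $f$, every critical point lies on an edge and the edges cut the surface into slit planes, so $\rho=b$. Edges persist under perturbation. Hence if $\rho(f)\leq q$, at least $b-q$ critical points of $f$, counted with multiplicity, lie on no edge. Consider the locus where the critical points have given multiplicities $n_j$. It has real codimension $2\sum(n_j-1)\geq\sum_{n_j>1}n_j$, and the values of $f$ at the critical points are local coordinates on it. A simple critical point that lies on no edge has the same value of $\Im f$ as some critical point with smaller $\Re f$. Choosing one such equation for each of these points gives independent real equations. This proves the bound.

Now let $\mathcal K=\Tot_\sigma\bbZ_{U_\sigma}$, where $\bbZ_{U_\sigma}$ is the constant sheaf extended by zero. Put $d=\dim_\bbR M$. By Poincar\'e duality, the $i$th homology group in the statement is $\mathbb H_c^{d-i}(O,\mathcal K)$. The stalk of $\mathcal K$ at $f$ is the complex of a matroid of rank $\rho(f)$. So the $q$th homology sheaf is supported on $\{\rho\leq q\}$, and its group $H_c^{d-p}$ vanishes unless $p\geq b-q$. The hypercohomology spectral sequence finishes the proof.
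\end{proof}

Define $K=\Tot_S\tC(U_S)$, where $S$ ranges over the acyclic systems of trivial arcs.

\begin{prop}\label{koszul}
Suppose that Theorem \ref{functions} holds for the Hurwitz spaces of all surfaces with first Betti number less than $b$. Then $K\geq\min(b,N-2)$.
\end{prop}
\begin{proof}
Filtering by $|S|$ and applying Lemma \ref{cover} with $O=U_S$, we get $\Tot_{\tau\in\cA}C_*(U_\tau)\geq b$. The augmented version $A=\Tot_{\tau\in\cA}\tC(U_\tau)$ is an extension of this complex by $\bbZ\langle\cA\rangle[-1]$. So $A\geq\min(b,N-2)$ by Proposition \ref{nerve}.

The complex $K$ is the subcomplex of $A$ where $\sigma=\emptyset$. Consider a term $\tau=\sigma\sqcup S$ with $\sigma\neq\emptyset$. Then $\Sigma_\tau$ consists of $|S|$ discs of degree one, whose Hurwitz spaces are points, and a connected surface with first Betti number $b-|\sigma|$ and degree $N-|S|$. By Lemma \ref{cut} and the hypothesis,
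\[\tC(U_\tau)[|\tau|]\geq(N-|S|-2)+|\sigma|+|S|\geq N-1.\]
Thus $A/K\geq N-1$, and the proposition follows.
\end{proof}

\subsection{Filtering by pole order}\label{sec:filter}
A trivial edge cuts off one sheet of $f$. So Proposition \ref{koszul} compares $M$ with Hurwitz spaces of lower degree on the same surface. To use this, we place all degrees in one filtration.

Let $g\geq1$. For $\bn\in\bbN^k$, let $Z_\bn$ be the space of $C\in\cT(\Sigma)$ and nonconstant meromorphic functions $f$, with poles only at the $p_i$, such that:
\begin{itemize}
\item if $n_i=2a$, the pole at $p_i$ has order at most $a$;
\item if $n_i=2a-1$, it has order at most $a$, and the coefficient of $z^{-a}$ lies in $\bbR_{\geq0}$.
\end{itemize}
These spaces increase with $\bn$. By Lemma \ref{transverse} they are manifolds with corners, so each is homotopy equivalent to its interior. We have $Z_{2\ba}=X_\ba\times\bbR^k$. If all $a_i\geq1$, then $Z_{2\ba-\mathbf 1}$ has interior $\Hur(\Sigma,\ba)$, and is a covering space of the real oriented blow-up of $X_\ba$ along its normal crossing divisor.

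A \textbf{symbol} is an integer $n\geq0$, or a pair $n/n'$ with $n>n'\geq0$. Symbols $s_1,\dots,s_k$ determine a cube of complexes $\tC(Z_\bn)$: we set $n_i=n$ if $s_i=n$, and let $n_i\in\{n',n\}$ if $s_i=n/n'$. Write $[s_1,\dots,s_k]$ for the total cofiber. In any one position, with the other symbols fixed, there are cofiber sequences
\begin{equation}\label{triple}
[n']\to[n]\to[n/n'],\qquad [n'/n'']\to[n/n'']\to[n/n'].
\end{equation}
For $a\geq1$, we abbreviate $\theta_a=(2a-1)/(2a-2)$.

\begin{lem}\label{rotate}
In any one position, $[2a/(2a-1)]$ is equivalent to $[\theta_a]$ shifted up by one.
\end{lem}
\begin{proof}
Fix the other entries of $\bn$. For $A\subset\bbC$, let $Z(A)$ be the locus where the pole order is at most $a$ and the coefficient of $z^{-a}$ lies in $A$. Let $A_\pm$ be the closed upper and lower half-planes. If $\ell$ is $\bbR_{\geq0}$ or $\bbR_{\leq0}$, then $Z(\ell)\to Z(A_\pm)$ is an equivalence. Indeed $Z(0)$ lies in the boundary of both spaces, so it may be removed, and then rotating the tangent direction identifies the larger space with the product of the smaller one and an interval. By excision,
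\begin{align*}
C_*(Z(\bbC),Z(\bbR_{\geq0}))&\simeq C_*(Z(\bbC),Z(A_-))\simeq C_*(Z(A_+),Z(\bbR))\\
&\simeq C_*(Z(\bbR),Z(\bbR_{\leq0}))[1]\simeq C_*(Z(\bbR_{\geq0}),Z(0))[1].
\end{align*}
These equivalences are natural in the other entries of $\bn$.
\end{proof}

Suppose that all $a_i\geq1$, and let $\Lambda=\{i\mid a_i\geq2\}$. Let $\Theta_\ba$ be the complex with symbol $\theta_{a_i}$ for $i\in\Lambda$ and symbol $1$ elsewhere. Let $\Theta'_\ba$ be obtained from it by replacing each $\theta_{a_i}$ with $(2a_i-1)/(2a_i-3)$. In defining $\Theta_\ba'$, we allow the ray $\bbR_{\geq0}$ in the condition $n_i=2a_i-3$ to be replaced by any other ray from the origin. By rotation, this does not affect complexes with the symbol $(2a_i-2)/(2a_i-3)$.

\begin{lem}\label{factor}
For a suitable choice of these rays, the natural map $H_*(\Theta'_\ba)\to H_*(\Theta_\ba)$ factors through $H_*(K)$.
\end{lem}
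\begin{proof}
If $\Lambda=\emptyset$, all three complexes are equivalent to $\tC(M)$. Assume $\Lambda\neq\emptyset$.

\emph{Adding faces to $M$.} For each acyclic system $S$ of trivial arcs, enlarge $U_S$ by allowing $\Re w_\alpha=-\infty$, for $\alpha\in S$, in the coordinates of Lemma \ref{cut}. Since the cuts can be made one at a time, these charts glue to a manifold with corners $\widehat M$ with interior $M$. Let $\partial_S$ be the closed face where all arcs of $S$ are at infinity, with $\partial_\emptyset=\widehat M$. Both $U_S$ and $\partial_S$ include as equivalences into the open set where each arc of $S$ is an edge or is at infinity. The first is its interior, and the second is reached by moving the $w_\alpha$ to the left. Hence $K\simeq\Tot_S\tC(\partial_S)$, and we obtain a map $H_*(K)\to H_*(\widehat M,\partial\widehat M)$.

\emph{Mapping to $X_\ba$.} Extend $M\to X_\ba$ to $\pi:\widehat M\to X_\ba$ by cutting along the arcs at infinity and discarding the sheets that they cut off. This lowers the pole order at $p_i$ by the number of such arcs on the $i$th circle.

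We check that $\pi$ is continuous. Let $f'$ be the function obtained by cutting along $S$, with critical values in $\{|w|<R\}$. On the component of $\{|f'|\geq R\}$ around $p_i$, we can write $f'=u^{a'}$ for a coordinate $u$ with $u(p_i)=\infty$. For $\Re w_\alpha\ll0$, reattaching the sheets replaces this disc by the corresponding part of a polynomial
\[P(u)=u^{a'}(1+\epsilon_1u+\dots+\epsilon_ju^j),\]
namely the one obtained by attaching the same slit planes to $u^{a'}$. The branch of $P^{1/a'}$ tangent to the identity at $0$ has a univalent inverse on the disc of radius $\min_\alpha|w_\alpha|^{1/a'}$. By Koebe's quarter theorem, the nonzero roots of $P$ tend to infinity with the $w_\alpha$. Thus $P\to u^{a'}$. So the gluing maps converge, and the curve and function converge to those of $f'$, locally uniformly in $f'$.

Let $\cN\subset X_\ba$ be a regular neighborhood of the divisor where the pole order drops at some $i\in\Lambda$. We choose it so that its preimage $\cN^+\subset Z_{2\ba-\mathbf 1}$ is an open collar of the corresponding faces. Passing to interiors gives
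\[H_*(\Theta_\ba)=H_*(Z_{2\ba-\mathbf 1},\cN^+)=H_*(M,M\cap\cN^+)=H_*(\widehat M,\pi^{-1}\cN).\]
Since $\partial\widehat M\subset\pi^{-1}\cN$, we get a map $H_*(K)\to H_*(\Theta_\ba)$.

\emph{Restricting to one arc per pole.} Choose a trivial arc $\alpha_i$ on the $i$th circle for each $i\in\Lambda$. Let $M'\subset\widehat M$ be the open set where no other arc is at infinity. On $M'$ the polynomials above are $u^{a-1}(1+\epsilon u)$, with $a=a_i$, and their nonzero critical value is
\[w=\frac1a\Bigl(-\frac{a-1}{a\epsilon}\Bigr)^{a-1}.\]
As $\Re w\to-\infty$ with $\Im w$ bounded, $\arg\epsilon$ converges. So does the tangent direction at $p_i$, along which $\epsilon u^a>0$. Therefore the identity of $M$ extends to a lift $M'\to Z_{2\ba-\mathbf 1}$ of $\pi$. With respect to the limiting direction, the leading coefficient of $f'=u^{a-1}$ lies on a ray that depends only on $\alpha_i$. We use these rays to define $\Theta'_\ba$.

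For $I\subset\Lambda$, the lift sends the face of $M'$ where the $\alpha_i$, $i\in I$, are at infinity to the space $Z_\bn$ with $n_i=2a_i-3$ on $I$ and $n_i=2a_i-1$ elsewhere. On interiors, this map forgets the heights and rotates the tangent directions by fixed angles, so it is an equivalence. Thus $\Theta'_\ba$ is the total cofiber of the cube of faces of $M'$, which maps to $\Tot_S\tC(\partial_S)\simeq K$. The composite to $H_*(\Theta_\ba)$ is the natural map, since both maps $\widehat M\leftarrow M'\to Z_{2\ba-\mathbf 1}$ lie over $X_\ba$ and restrict to the identity on $M$.
\end{proof}

\subsection{The induction}

Call $0$, $1$ and $\theta_a$ the \textbf{basic symbols}, and give them weights $0$, $1$ and $a$ respectively.

\begin{proof}[Proof of Theorem \ref{functions}]
The case $g=0$ was treated in \S\ref{sec:edges}, and for $k=0$ there is nothing to prove. For $g,k\geq1$, we prove the theorem by induction on $b$, together with the following statement:
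\begin{equation}\label{weights}
[s_1,\dots,s_k]\geq N-2\quad\text{for basic symbols of total weight $N$.}
\end{equation}
For fixed $b$, we first prove \eqref{weights}, by induction on $N$.

Suppose some $s_i$ is $0$. If $k=1$, the space is empty and the claim holds. If $k>1$, forgetting $p_i$ and its direction is a fiber bundle with contractible fibers, and it lowers $b$. So the claim holds in this case too. By \eqref{triple}, a symbol $\theta_1$ can be reduced to the symbols $1$ and $0$; the loss of one in weight for the latter is made up by a shift. It remains to treat the complexes $\Theta_\ba$.

If $N\geq b$, we use Riemann--Roch. A vertex of the cube is contractible as soon as some $n_i$ is odd. The only other possible vertex is $Z_{2\ba-\mathbf 2}$, which is equivalent to a sphere of dimension $2(N-k-g)-1$. So $\Theta_\ba$ can have homology only in degree $2(N-k-g)-1+k$, and this is at least $N-2$.

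If $N<b$, then $K\geq N-2$ by Proposition \ref{koszul}. By \eqref{triple}, the fiber of $\Theta'_\ba\to\Theta_\ba$ is an iterated extension of the complexes obtained from $\Theta_\ba$ by replacing $\theta_{a_i}$ with $(2a_i-2)/(2a_i-3)$ for $i$ in a nonempty set $I\subset\Lambda$. By Lemma \ref{rotate} and induction on the weight, each of these is $\geq(N-|I|-2)+|I|$. So $H_j(\Theta'_\ba)\to H_j(\Theta_\ba)$ is surjective for $j<N-2$. By Lemma \ref{factor} it is also zero in these degrees. This proves \eqref{weights}.

Now let $\bn$ be $2\ba-\mathbf 1$ or $2\ba$, and let $\ell$ be a large odd integer. By Riemann--Roch, every vertex of the cube defining $[\ell/n_1,\dots,\ell/n_k]$ other than $Z_\bn$ is contractible. So this complex is equivalent to $\tC(Z_\bn)[k]$. By \eqref{triple}, it is an iterated extension of complexes whose $i$th symbol is $n/(n-1)$ for some $n\geq2a_i$. Such a symbol is either $\theta_a$ with $a\geq a_i+1$ or, by Lemma \ref{rotate}, a shift by one of $\theta_a$ with $a\geq a_i$. Hence \eqref{weights} gives $\tC(Z_\bn)[k]\geq N+k-2$, as required.
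\end{proof}

\section{Proof of the $h$-principle}\label{sec:h}

Fix $g\geq2$ and $\ba\in\bbN^k$ with $m=2g-2-N\geq0$, and put $L=\Omega^1_C(-D)$. We say that a continuous section $s$ of $J^1L$ is \textbf{singular} at $p_i$ if $s_0(p_i)=0$, and singular at any other point $q$ if $s(q)=0$. Let $\widetilde\cH^{\tp}$ be the bundle over $\cT=\cT_{g,k}$ of sections with no singular point. Let $\widetilde\cH\subset Y_\ba$ be the set of forms whose first jet lies in $\widetilde\cH^{\tp}$.

\begin{thm}\label{marked}
We have $H_i(\widetilde\cH^{\tp},\widetilde\cH)=0$ for $i\leq\lfloor m/2\rfloor$.
\end{thm}

If $\ba$ lists the parts of $\mu$ greater than $1$, then $\cH_{g,\mu}\to\cH_{g,\mu}^{\tp}$ is the homotopy quotient of $\widetilde\cH\to\widetilde\cH^{\tp}$ by a mapping class group. So Theorem \ref{marked} implies the vanishing in Theorem \ref{hprinciple}.

\subsection{Finite dimensional approximations}
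Trivialize the universal pointed curve and the bundle $J^1L$ smoothly over $\cT$, and choose local holomorphic coordinates at the $p_i$ that vary smoothly. For $n\geq0$, let $F$ be the complement of the zero section in $E\oplus\bbC^n$, and put $d=\dim_\bbR F$. Define
\[\psi:F\to\bbC^{N+n}\]
by sending $(\omega,t)$ to $t$ together with the Taylor coefficients of $\omega$ of order less than $a_i$ at each $p_i$. We list the Taylor coefficients first. Then $\psi^{-1}(0)=Y_\ba$.

Let $\omega^\flat$ be obtained from $\omega$ by subtracting these Taylor polynomials, multiplied by bump functions. It is a smooth section of $L$, and $(\omega^\flat,\partial\omega^\flat)$ is a smooth section $j^1\omega^\flat$ of $J^1L$. Given smooth sections $\lambda_1,\lambda_2,\dots$ of $J^1L$, we attach to $x=(\omega,t)\in F$ the section
\[s_x=j^1\omega^\flat+\sum_{l=1}^{N+n}\psi_l(x)\lambda_l.\]
It is linear in $x$ on each fiber, and equals $j^1\omega$ on $Y_\ba$.

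A \textbf{type} is a pair $T=(I,c)$ with $I\subset\{1,\dots,k\}$ and $c\in\bbN$. Its size is $r=|I|+c$. Let $\Conf_c\to\cT$ be the bundle of $c$-element subsets $Q\subset C-\{p_1,\dots,p_k\}$. Let $F_T\subset F\times_\cT\Conf_c$ be the locus where $s_x$ is singular on $Q$ and at each $p_i$ with $i\in I$. Put $Y_T=F_T\cap\psi^{-1}(0)$.

The universal cover of $\Conf_c$ is $\cT_{g,k+c}$. Over it, $Y_T$ pulls back to $Y_{\ba'}$, where $\ba'$ is obtained from $\ba$ by adding $1$ to the entries in $I$ and appending $c$ entries equal to $2$.

We choose the $\lambda_l$ generically, so that the following hold for all $n$.
\begin{enumerate}
\item The sections $\lambda_{N+1},\lambda_{N+2},\dots$ are independent, and their span is dense in the continuous sections.
\item If $n\geq3r$, then $\lambda_{N+1},\dots,\lambda_{N+n}$ span the sum of the fibers of $J^1L$ at any $r$ distinct points.
\item Each $F_T$ is cut out transversely, so is a manifold of real dimension $d-2r$, and $\psi|_{F_T}$ is transverse to $0$.
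\end{enumerate}
Conditions (2) and (3) follow from parametric transversality. For (2), the $2r\times n$ matrices that are not surjective have complex codimension $n-2r+1>r$. For (3), where $\psi(x)\neq0$, varying the $\lambda_l$ varies $s_x$ arbitrarily. Where $\psi(x)=0$, the equations of $F_T$ and the equation $\psi=0$ are jointly transverse by Lemma \ref{transverse} for $\ba'$.

Let $F^{\rm ns}\subset F$ be the set where $s_x$ has no singular point. Then
\begin{equation}\label{approx}
\operatorname{colim}_nH_*(F^{\rm ns})\cong H_*(\widetilde\cH^{\tp}).
\end{equation}
Indeed, consider the pairs $(\omega,u)$, with $\omega\in E$ and $u$ a continuous section, such that $s_{(\omega,0)}+u$ has no singular point. They form a vector bundle over $\widetilde\cH^{\tp}$. They also form an open subset of the product of $E$ with a Banach space. By (1), compact families in this open set, and homotopies between them, can be approximated by ones in which $u$ lies in the span of $\lambda_{N+1},\dots,\lambda_{N+n}$ for some $n$.

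\subsection{Resolving the discriminant}\label{sec:resolve}

\begin{proof}[Proof of Theorem \ref{marked}]
Put $h=\lfloor m/2\rfloor$ and take $n$ large. We first claim that, for every type $T$ of size $r$ and every local system pulled back from $\Conf_c$,
\begin{equation}\label{term}
H_i(F_T,Y_T)=0\qquad\text{for }i\leq h-r.
\end{equation}
There is nothing to prove if $r>h$. Otherwise, by (2), $F_T$ is the complement of the zero section in a vector bundle of large rank over $\Conf_c$. So in the relevant degrees we may replace $F_T$ by $\Conf_c$. By Theorem \ref{forms}, the map $Y_{\ba'}\to\cT_{g,k+c}$ has no relative homology in degrees $\leq m-|I|-2c$. The same then holds for $Y_T\to\Conf_c$, with any local coefficients. Finally $m-|I|-2c\geq m-2r\geq h-r$, which proves \eqref{term}.

Let $j:\bbC^{N+n}-0\to\bbC^{N+n}$ be the inclusion, and put $\cE=\psi^*Rj_*\bbZ$. This is the cone of a Gysin map $\bbZ_{\psi^{-1}(0)}\to\bbZ$ of degree $2(N+n)$. We use the same name for its pullbacks. If $A\to F$ is a manifold of dimension $\delta$ on which $\psi$ is transverse to $0$, then Poincar\'e duality gives
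\begin{equation}\label{pd}
H_c^{\delta-i}(A,\cE)\cong H_i(A,A\cap\psi^{-1}(0)),
\end{equation}
with coefficients in the orientation system of $A$.

Let $\mathcal X$ be the space of pairs $(x,\nu)$, where $x\in F$ and $\nu$ is a probability measure supported on the singular points of $s_x$, with the weak topology on measures. Being singular is a closed condition on $x$ and the point of the curve, so $\mathcal X\to F-F^{\rm ns}$ is proper. By (3), no $s_x$ has more than $d/2$ singular points, so the fibers are simplices. By proper base change,
\[H_c^*(F-F^{\rm ns},\cE)\cong H_c^*(\mathcal X,\cE).\]

Filter $\mathcal X$ first by the size $r$ of the support of $\nu$, and then by the number $c$ of its points other than the $p_i$. This is a finite filtration by closed sets. Its strata are bundles of open $(r-1)$-simplices over the $F_T$ with $r\geq1$. Such a stratum has dimension $d-r-1$, and its orientation system comes from $\Conf_c$. By \eqref{term} and \eqref{pd}, it has no compactly supported cohomology with coefficients in $\cE$ in degrees $\geq d-h-1$. The same therefore holds for $F-F^{\rm ns}$.

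The case $r=0$ of \eqref{term} gives $H_c^p(F,\cE)=0$ for $p\geq d-h$. By the long exact sequence, $H_c^p(F^{\rm ns},\cE)=0$ for $p\geq d-h$. By \eqref{pd}, this says that $H_i(F^{\rm ns},\widetilde\cH)=0$ for $i\leq h$. Now apply \eqref{approx}.
\end{proof}

\subsection{Optimality}

\begin{prop}\label{sharp}
Let $m=m_1(\mu)$. The map $H_i(\cH_{g,\mu},\bbF_2)\to H_i(\cH_{g,\mu}^{\tp},\bbF_2)$ is not surjective for any $i>m/2$.
\end{prop}
\begin{proof}
We construct a map $\phi:\cH_{g,\mu}^{\tp}\to\Omega^\infty S^\infty$. Choose a splitting $J^1L\cong L\oplus(\Omega^1_C\otimes L)$ over the universal family. A nowhere zero section $s=(s_0,s_1)$ gives a section $s_0/s_1$ of the fiberwise one-point compactification of $TC$. Embed $C$ in $\bbR^n$, with normal bundle $\nu$. Composing the Pontryagin--Thom collapse with this section gives
\[S^n\to C^\nu\to C^{\nu\oplus TC}=C_+\wedge S^n\to S^n.\]
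Doing this in families and letting $n\to\infty$ defines $\phi$.

If $s=j^1\omega$, then $s_0/s_1$ vanishes exactly at the $m$ simple zeros of $\omega$, and its derivative there is the identity. So on $\cH_{g,\mu}$, the map $\phi$ is homotopic to the collapse map of these $m$ points. It therefore factors through the Barratt--Priddy map $B\mathfrak S_m\to\Omega^\infty S^\infty$.

The ring $\bigoplus_jH_*(B\mathfrak S_j,\bbF_2)$ is a polynomial ring, homogeneous for the grading by $j$. Its generators include the point class $x\in H_0(B\mathfrak S_1)$ and the nonzero class $y\in H_1(B\mathfrak S_2)$. The ring $H_*(\Omega^\infty S^\infty,\bbF_2)$ is obtained from it by inverting $x$ \cite[\S I.4]{CLM}. So $x^{m-2i}y^i$ does not come from $B\mathfrak S_m$ when $2i>m$.

We show that this class does come from $\cH_{g,\mu}^{\tp}$. Fix a point $(C,D,s)$ over the component of degree $m$, and deform $s$ to be $(1,0)$ on a small trivialized disc away from $D$. Varying $s$ on the disc gives a map $\Omega^2S^3\to\cH_{g,\mu}^{\tp}$. Its composite with $\phi$ is the translate to degree $m$ of the loop map
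\[\Omega^2S^3\to\Omega^2S^2\to\Omega^\infty S^\infty\]
induced by the Hopf map. This loop map sends a generator of $\pi_1$ to the nonzero element of $\pi_1(\Omega^\infty S^\infty)=\bbZ/2$, whose homology class is $x^{-2}y$. The $i$th Pontryagin power of the generator therefore gives a class in $H_i(\cH^{\tp}_{g,\mu},\bbF_2)$ with image $x^{m-2i}y^i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hprinciple}]
The vanishing follows from Theorem \ref{marked}. By Proposition \ref{sharp}, the relative homology with $\bbF_2$ coefficients is nonzero in degree $\lfloor m_1(\mu)/2\rfloor+1$. Since the lower integral groups vanish, the integral group in this degree is nonzero by universal coefficients.
\end{proof}

\section{Stable homology of $\cH_{g,\mu}$}\label{sec:stable}

We use three results from \cite[\S5]{Tos}. The first two rest on the work of Randal-Williams \cite{RW} and Galatius--Madsen--Tillmann--Weiss \cite{GMTW}, and the third adapts an argument of Landesman--Levy \cite{LL}.
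\begin{enumerate}
\item[(a)] We have $H^i(\cH_{g,\mu}^{\tp},\bbQ)=0$ for $0<i<\lfloor2g/3\rfloor$.
\item[(b)] Let $(\cH_{g,\mu}^1)^{\tp}$ be the topological model with an extra framed point $q\notin D$ at which $s_0(q)\neq0$. The stabilization map is compatible with a map $(\cH^1_{g,\mu})^{\tp}\to(\cH^1_{g+1,\mu+1+1})^{\tp}$, which is an isomorphism on $H_i$ for $i<\lfloor2g/3\rfloor$.
\item[(c)] If $H^1(\cH_{g,\mu},\bbQ)=H^2(\cH_{g,\mu},\bbQ)=0$, then $\Pic(\cH_{g,\mu})\cong H^2(\cH_{g,\mu},\bbZ)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{rational} and Corollary \ref{picard}]
The theorem follows from Theorem \ref{hprinciple} and (a). The Gysin sequence of the $\bbC^*$-bundle $\cH_{g,\mu}\to\mathbb P\cH_{g,\mu}$ then gives the cohomology of $\mathbb P\cH_{g,\mu}$. If $m_1(\mu)\geq6$ and $g\geq5$, then degrees $1$ and $2$ are in the stable range. So $H^2(\cH_{g,\mu},\bbZ)$ is finite, and (c) applies.
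\end{proof}

\begin{proof}[Proof of Corollary \ref{stabilization}]
Apply Theorem \ref{marked} with one additional entry $0$ in $\ba$, corresponding to the point $q$. Adding a framing at $q$ multiplies both spaces by $\bbC^*$. So $\cH^1_{g,\mu}\to(\cH^1_{g,\mu})^{\tp}$ is an isomorphism on $H_i$ for $i<\lfloor m_1(\mu)/2\rfloor$, and the same holds in genus $g+1$. We conclude by (b).
\end{proof}

\end{document}
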